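\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\dH}{\dim_{\mathcal H}}
\newcommand{\dF}{\dim_{\mathcal F}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Packing by rigid motions and $L^1$ circular means]{Packing planar sets by rigid motions and the decay of $L^1$ circular means}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For Borel sets $E,Z\subset\R^2$ and $G\subset O(2)$, consider the union
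\[
GE+Z=\bigcup_{g\in G,\ z\in Z}(gE+z).
\]
If $s=\dH E\ge1$, we show that $GE$ has Fourier dimension at least $\dH G-(2-s)/3$. Hence $GE+Z$ has positive area when $\dH G+\dH Z>2+(2-s)/3$. Wolff's optimal estimate for $L^2$ circular means gives $(2-s)/2$ in place of $(2-s)/3$. The main step is a weighted $L^3$ estimate for Fourier transforms of fractal measures on curves. It also shows that the $L^1$ circular means of one-dimensional measures have decay exponent exactly $1/3$, which answers a question of Wolff in that dimension. For $s=1$, the packing theorem fails for families of motions that are not products.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Packing problem in the plane}
Let $E(2)=O(2)\times\R^2$ be the group of rigid motions $\theta(x)=gx+z$. For $E\subset\R^2$ and $\Theta\subset E(2)$, let $\Theta(E)$ be the union of the copies $\theta(E)$, $\theta\in\Theta$. How large can $E$ and $\Theta$ be if $\Theta(E)$ has zero area? For a segment, the question goes back to Besicovitch \cite{Bes}. For a circle, Wolff \cite{Wolff00} showed that a set of centers of dimension greater than one forces positive area.

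Iosevich, Mattila, Palsson, Pham, Pham, Senger and Shen \cite{IMP} treated arbitrary Borel sets $E$ and product families $\Theta=G\times Z$. Combined with the estimates of Mattila \cite{Mat87} and Wolff \cite{Wolff99}, their planar result reads as follows. Here $\dH$ and $\dF$ denote Hausdorff and Fourier dimension, and
\[
c_0(s)=\max\{\min\{s,1/2\},\,s/2\}.
\]

\begin{known}[{\cite[Theorem 1.4]{IMP}}]\label{thmA}
Let $E,Z\subset\R^2$ and $G\subset O(2)$ be nonempty Borel sets, and put $s=\dH E$. Then $\dF(GE)\ge c_0(s)+\dH G-1$. If $c_0(s)+\dH G+\dH Z>3$, then $\mathcal L^2(GE+Z)>0$.
\end{known}

The proof passes, by the Cauchy--Schwarz inequality, to the $L^2$ average of a Fourier transform over a circle. For such averages the exponent $c_0(s)$ cannot be improved. Recently Cheong, Pham and Shen \cite{CPS} removed the product assumption from the statement on area, as conjectured in \cite{IMP}. Their theorem gives the same exponent.

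\subsection{Packing sets by product families}
Our first result goes beyond the $L^2$ exponent. Put
\[
c(s)=\tfrac13\min\{2s,\,1+s\}.
\]

\begin{theorem}\label{thm_pack}
Let $E,Z\subset\R^2$ and $G\subset O(2)$ be nonempty Borel sets, and put $s=\dH E$.
\begin{itemize}
\item[(i)] $\dF(GE)\ge c(s)+\dH G-1$.
\item[(ii)] If $c(s)+\dH G+\dH Z>3$, then $\mathcal L^2(GE+Z)>0$.
\item[(iii)] If $0<u<2$ and $c(s)+\dH G+\dH Z>1+u$, then $\dH(GE+Z)\ge u$.
\end{itemize}
\end{theorem}

\begin{remark}
We have $c(s)>c_0(s)$ for $3/4<s<2$. For $s=1$, the condition on $\dH G+\dH Z$ drops from $5/2$ to $7/3$. We do not know whether Theorem \ref{thm_pack} is sharp.
\end{remark}

\subsection{Circular means and a weighted estimate}
Let $\sigma_p(s)$ be the supremum of the numbers $\sigma$ such that
\[
\|\widehat\mu(R\,\cdot)\|_{L^p(S^1)}\le C_\sigma R^{-\sigma},\qquad R\ge1,
\]
for all measures $\mu$ on the unit disc with $\mu(B(x,r))\le r^s$ for all $x$ and $r$. Wolff \cite{Wolff99} completed the proof that $\sigma_2(s)=c_0(s)/2$. He raised the problem for $p<2$ and linked it to the Furstenberg set problem. S.~Wu \cite{Wu} later proved that $\sigma_p(1)=1/(2p)$ for $9/5\le p\le2$. This gives $\sigma_1(1)\ge5/18$, the best earlier bound known to us.

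The main result of this paper is the following.

\begin{theorem}\label{thm_main}
Let $\mathcal C\subset\R^2$ be a compact $C^2$ curve with nonvanishing curvature. Let $1\le s\le2$, $0<\alpha\le1$ and $R\ge1$. Suppose that $\mu$ is a measure on $B(0,1)$, that $\gamma$ is a complex measure on $\mathcal C$, and that
\[
\mu(B(x,r))\le r^s,\qquad |\gamma|(B(x,r))\le r^\alpha\qquad(x\in\R^2,\ r\ge1/R).
\]
Then for every $\e>0$,
\[
\Big(\int|\widehat\gamma(Rx)|^3\,d\mu(x)\Big)^{1/3}\le C(\mathcal C,s,\alpha,\e)\,R^{\frac12\left(\frac{2-s}3-\alpha\right)+\e}.
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $0<s\le2$ and $0<\alpha\le1$.
\begin{itemize}
\item[(i)] If $\mu$ is an $s$-Frostman measure on $B(0,1)$ and $\gamma$ is an $\alpha$-Frostman measure on $S^1$, then for $R\ge1$ and $\e>0$,
\[
\int|\widehat\mu(R\xi)|\,d\gamma(\xi)\lesssim R^{-\frac12(c(s)+\alpha-1)+\e}.
\]
\item[(ii)] We have $\sigma_1(s)\ge c(s)/2$, and $\sigma_1(1)=1/3$.
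\end{itemize}
\end{corollary}

\begin{remark}\leavevmode
\begin{itemize}
\item[(i)] The power of $R$ in Theorem \ref{thm_main} is sharp for the circle when $s=\alpha=1$, and for the parabola when $1\le s<2$ and $\alpha=(2-s)/3$. See Section \ref{sec_ex}. We do not determine $\sigma_1(s)$ for $1<s<2$.
\item[(ii)] The exponent $(1+s)/3$ was obtained by Guth, Iosevich, Ou and Wang \cite{GIOW} after removing the part of a measure that lies in heavy tubes. Nothing is removed in Corollary \ref{cor}.
\item[(iii)] The $L^p$ bounds of Orponen, Puliatti and Py\"or\"al\"a \cite{OPP}, which hold for large $p$, give some power decay when $\alpha>(2-s)/3$. Theorem \ref{thm_pack} requires the explicit rate.
\end{itemize}
\end{remark}

\subsection{Packing sets by arbitrary families}
The product assumption in Theorem \ref{thm_pack} cannot simply be dropped.

\begin{theorem}\label{thm_ex}
In each of the following cases there are compact sets $E\subset\R^2$ and $\Theta\subset E(2)$ with $\mathcal L^2(\Theta(E))=0$.
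\begin{itemize}
\item[(i)] $\dH E\ge1$ and $\dH\Theta\ge5/2$.
\item[(ii)] $\dH E\ge s$ and $\dH\Theta\ge2+(2-s)/3$, where $1<s<2$ is given.
\end{itemize}
\end{theorem}

Together with \cite{CPS}, part (i) shows that for $1/2\le\dH E\le1$ the threshold for arbitrary families is exactly $5/2$. Part (ii) suggests the following statement, which we have not been able to prove.

\begin{conjecture}
If $E\subset\R^2$ and $\Theta\subset E(2)$ are Borel sets with $\dH E=s>1$ and $\dH\Theta>2+(2-s)/3$, then $\mathcal L^2(\Theta(E))>0$.
\end{conjecture}

To prove Theorem \ref{thm_main}, we turn a large level set of $\widehat\gamma$ into a random point together with a random direction. Constructive interference removes entropy from the point across that direction. The Furstenberg set theorem, applied on short ranges of scales, then removes entropy along the direction. Mann's theorem on sums of sets of integers adds up these losses, and the total contradicts the hypothesis on $\mu$.

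The first step is a form of the $L^2$ ball inflation of Liu \cite{Liu} and Gan, Liu and Wu \cite{GLW}. Three-parameter branching functions for points and lines appear in Cohen, Pohoata and Zakharov \cite{CPZ}. Furstenberg estimates were applied to circular means in \cite{Wu}. For the passage from regular to general configurations in incidence problems, see also \cite{RW,CSWZ}.

Section \ref{sec_pre} contains the lemmas on entropy and sumsets. Theorem \ref{thm_main} is proved in Section \ref{sec_main}, and its consequences in Section \ref{sec_cons}. Section \ref{sec_ex} gives the examples, including those of Theorem \ref{thm_ex}.

\section{Preliminaries}\label{sec_pre}
We use $\lesssim$ and $\approx$ for inequalities up to constants independent of the scale, and put $\widehat\mu(\xi)=\int e^{-2\pi ix\cdot\xi}\,d\mu(x)$. A measure is $s$-Frostman if $\mu(B(x,r))\lesssim r^s$ for all $x$ and $r$. The Fourier dimension of a planar set is the supremum of the $a\le2$ for which it contains the compact support of a probability measure with $|\widehat\mu(\xi)|^2\lesssim|\xi|^{-a}$. For Frostman's lemma and energy integrals, see \cite{Mat15}.

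\subsection{Entropy profiles}
Let $\delta=2^{-N}$, where $N$ runs through an infinite set of positive integers. As the length of a dyadic interval, $\delta^b$ stands for $2^{-\lfloor bN\rfloor}$. We write $[y]_b$ for the left endpoint of the dyadic interval of this length containing $y$.

For each $N$, let $(X,v)$ be a random element of $B(0,1)\times[0,1)$. We regard $v$ as the slope of a line through $X=(X_1,X_2)$. A triple $u=(b,p,q)\in[0,1]^3$ is \emph{admissible} if $p\le b+q$, and all triples below are admissible. Define
\[
W(u)=\big([v]_b,\ [X_2-[v]_bX_1]_p,\ [X_1]_q\big).
\]
A value of $W(u)$ specifies an interval of slopes and a parallelogram of vertical width $\delta^p$ over an interval of length $\delta^q$. We call this parallelogram a \emph{cell of type $u$}.

One random variable \emph{determines} another if each value of the first is compatible with boundedly many values of the second. The identity $X_2-v'X_1=(X_2-vX_1)-(v'-v)X_1$ and admissibility give three facts.
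\begin{itemize}
\item If $u\le u'$ coordinatewise, then $W(u')$ determines $W(u)$.
\item The pair $(W(u),W(u'))$ determines $W(\max\{u,u'\})$.
\item A value of $W(u)$ is compatible with $O(\delta^{-t})$ values of $W(u+te_i)$.
\end{itemize}

Let $\iota(u)$ be the random variable $-N^{-1}\log_2\Prob(W(u)=w)$, evaluated at $w=W(u)$. The sequence $(X,v)$ is \emph{uniform} if every $\iota(u)$ converges in probability to a constant $H(u)$. We then call $H$ a \emph{profile}. Since $W(u)$ takes $O(\delta^{-3})$ values, $H(u)$ is also the limit of its Shannon entropy divided by $N$. Conditioning does not increase entropy, so the three facts give $H(0)=0$ and, for $t\ge0$,
\begin{gather}
0\le H(u+te_i)-H(u)\le t,\label{H1}\\
H(u'+te_i)-H(u')\le H(u+te_i)-H(u)\quad\text{if }u\le u'\text{ and }u_i=u_i'.\label{H2}
\end{gather}
In particular, profiles are uniformly Lipschitz.

We will condition on events $\Omega$ with $\Prob(\Omega)=\delta^{o(1)}$. If $\Prob'=\Prob(\cdot\mid\Omega)$, then the atoms $C$ of any finite partition satisfy
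\begin{equation}\label{cond}
2^{-\sqrt N}\,\Prob(C)\le\Prob'(C)\le\Prob(C)/\Prob(\Omega),
\end{equation}
apart from atoms of total $\Prob'$-measure at most $2^{-\sqrt N}$.

\begin{lemma}\label{lem_unif}
Every sequence $(X,v)$ has a subsequence that becomes uniform after conditioning on events of probability $\delta^{o(1)}$. A pointwise limit of profiles is a profile.
\end{lemma}

\begin{proof}
If each value of $Y$ is compatible with at most $K$ values of $Y'$, then the sampled values satisfy $\Prob(Y'=y')\ge\eta\Prob(Y=y)/K$ outside an event of probability $\eta$. Hence $\iota$ is Lipschitz in $u$, up to errors tending to zero in probability. It therefore suffices to consider rational triples, which we enumerate.

We have $\iota(u)\le4$ with probability $1-o(1)$. Pigeonhole the values of $\iota$ at the first $k$ triples to accuracy $1/k$, where $k$ tends to infinity slowly with $N$. Condition on the most likely outcome. By \eqref{cond}, this changes $\iota$ by $o(1)$ in probability. Now pass to a subsequence along which the selected values converge. The second assertion follows by choosing a sufficiently late term from each of the given sequences.
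\end{proof}

\subsection{The theorems of Ren--Wang and Mann}
A dyadic $\Delta$-tube is the union of the lines $y=ax+b$ with $(a,b)$ in a dyadic $\Delta$-square of $[-1,1]\times\R$. We identify the tube with that square. A nonempty finite family of dyadic $\Delta$-squares is a $(\Delta,t,K)$-set if every ball of radius $r\in[\Delta,1]$ meets at most a fraction $Kr^t$ of them.

\begin{known}[{\cite[Theorem 4.1]{RW}}]\label{thmB}
Let $0<s\le1$, $0<t\le2$ and $\e>0$. There is $\eta>0$ such that the following holds for all small dyadic $\Delta$. Let $\mathcal P$ be a $(\Delta,t,\Delta^{-\eta})$-set of squares in $[0,1)^2$. Suppose that each $Q\in\mathcal P$ meets all members of a $(\Delta,s,\Delta^{-\eta})$-set $\mathcal T(Q)$ of $M$ tubes. Then
\[
\#\bigcup_Q\mathcal T(Q)\gtrsim M\Delta^{-\min\{t,\frac{s+t}2,1\}+\e}.
\]
\end{known}

\begin{known}[\cite{Mann}]\label{thmC}
Let $A,A'$ be sets of nonnegative integers containing $0$. Suppose that $\#(A\cap[1,y])\ge\beta y$ and $\#(A'\cap[1,y])\ge\lambda y$ for $y=1,\dots,n$. Then $\#((A+A')\cap[1,n])\ge\min\{1,\beta+\lambda\}n$.
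\end{known}

This finite form follows from the usual one, for Schnirelmann density, by adding all integers larger than $n$ to both sets.

\subsection{Some lemmas}
The first lemma expresses Theorem \ref{thmB} in terms of profiles.

\begin{lemma}\label{lem_inc}
Let $H$ be a profile, let $p=b+q$, and let $0<t_0\le1-p$. Put
\[
P(t)=H(b,p+t,q+t),\quad L(t)=H(b+t,p+t,q),\quad C(t)=H(b+t,p+t,q+t),
\]
and $\mathcal I(t)=P(t)+L(t)-C(t)-P(0)$. Suppose that $\psi,\chi\in(0,1]$ and that, for $0\le t'\le t\le t_0$,
\[
H(b+t',p+t,q+t)-P(t)\ge\psi t',\qquad C(t)-L(t)\ge\chi t.
\]
Then $\mathcal I(t)\ge\min\{1,\psi+\chi\}\,t$ for $0\le t\le t_0$.
\end{lemma}

\begin{proof}
Let $\Gamma=\inf_{0<t\le t_0}\mathcal I(t)/t$. By \eqref{H1} and \eqref{H2}, $\Gamma\ge0$, and we may assume $\Gamma<1$. For $t'\le t_0$,
\[
P(t')-P(0)=\mathcal I(t')+C(t')-L(t')\ge(\Gamma+\chi)t'.
\]

Fix $t\in(0,t_0]$. Given $W(b,p,q)$, an affine map takes its cell into $[0,1)^2$ and its interval of slopes onto $[0,1)$. In these coordinates, each variable below determines and is determined by the data beside it:
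\begin{itemize}
\item $W(b,p+t',q+t')$: the dyadic $\delta^{t'}$-square containing the point;
\item $W(b+t,p+t,q)$: the dyadic $\delta^t$-tube whose parameter square contains the line;
\item $W(b+t',p+t,q+t)$: the dyadic $\delta^t$-square containing the point, together with the slope to accuracy $\delta^{t'}$.
\end{itemize}
Take a small $\eta>0$, and let $t'$ range over a finite $\eta$-net of $[0,t]$ containing $0$ and $t$. Call a sample typical if each of these data, together with $W(b,p,q)$, has the probability predicted by $H$ within a factor $\delta^{\pm\eta}$. Samples are typical with probability $1-o(1)$.

Fix a value of $W(b,p,q)$ given which at least half of the samples are typical. Let $\mathcal P$ consist of the $\delta^t$-squares given which at least a quarter are typical. Let $\mathcal T(Q)$ consist of the tubes of typical samples in $Q$. Dividing probabilities, we find that
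\[
\#\mathcal T(Q)=\delta^{-(C(t)-P(t))+O(\eta)},\qquad
\#\bigcup_Q\mathcal T(Q)\le\delta^{-(L(t)-P(0))-O(\eta)}.
\]
In the same way, $\mathcal P$ is a $(\delta^t,\Gamma+\chi,\delta^{-O(\eta)})$-set and each $\mathcal T(Q)$ is a $(\delta^t,\psi,\delta^{-O(\eta)})$-set. Reducing the $\mathcal T(Q)$ to a common cardinality preserves these statements.

Apply Theorem \ref{thmB}, let $\eta\to0$, and take the infimum over $t$. This gives
\[
\Gamma\ge\min\{\Gamma+\chi,\ (\Gamma+\chi+\psi)/2,\ 1\}.
\]
Since $\chi>0$ and $\Gamma<1$, it follows that $\Gamma\ge\chi+\psi$.
\end{proof}

The next lemma is a form of Theorem \ref{thmC} for functions.

\begin{lemma}\label{lem_mann}
Let $f,g,m:[0,z]\to[0,1]$ be measurable. Suppose that
\[
m(a+b)\ge\min\{1,f(a)+g(b)\}
\]
for almost every $(a,b)$ with $a+b<z$ and $f(a)g(b)>0$. Suppose also that $\int_0^yf\ge\beta y$ for all $y\le z$, where $\beta>0$. Put $B(y)=\int_0^yg$.
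\begin{itemize}
\item[(i)] If $\lambda>0$ and $B(y)\ge\lambda y$ for all $y\le z$, then $\int_0^zm\ge\min\{1,\beta+\lambda\}z$.
\item[(ii)] If $\beta\le1/3$ and $B(y)\ge\beta y-\kappa$ for all $y\le z$, then
\[
\int_0^zm\ge\tfrac32(\beta z-\kappa)+\tfrac12B(z).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) We may take $z=1$. Fix a small $\eta>0$. By Lusin's theorem, there is a compact $K\subset\{f>0\}\cap(0,1)$, omitting measure at most $\eta^2$ of that set, on which $f$ is continuous. We may assume that $f$ is approximately continuous at every point of $K$. Choose $K'$ likewise for $g$, and put
\[
m^*(c)=\max\big\{\min\{1,f(a)+g(b)\}:a\in K,\ b\in K',\ a+b=c\big\},
\]
with $\max\emptyset=0$. This function is upper semicontinuous. For almost every $c\in(0,1)$, the hypothesis holds almost everywhere on the line $a+b=c$. Approximate continuity then gives $m(c)\ge m^*(c)$.

For a large integer $n$, let $f_i$ be the maximum of $f$ on $K\cap[i/n,(i+1)/n]$, and define $g_j$ similarly. Then $\sum_{i<k}f_i\ge\beta k-\eta^2n$. Let $i_0$ minimize $\sum_{i<k}f_i-(\beta-\eta)k$ over $0\le k\le n$. Then $i_0\le\eta n$, and the average of $f_{i_0},\dots,f_k$ is at least $\beta-\eta$ for every $k\in[i_0,n)$. Choose $j_0$ likewise, and put $n'=n-i_0-j_0$.

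For a large integer $M$, let $A$ be the union of the blocks
\[
\{iM,\ iM+1,\ \dots,\ iM+\lceil Mf_{i_0+i}\rceil\},\qquad 0\le i<n',\quad f_{i_0+i}>0.
\]
Define $A'$ from $g$ in the same way. These sets satisfy the hypotheses of Theorem \ref{thmC} up to $n'M$, with densities $\beta-\eta$ and $\lambda-\eta$.

The sum of the $i$th block of $A$ and the $j$th block of $A'$ can meet $(kM,(k+1)M]$ only if $|i+j-k|\le1$. It meets that interval in its last point or in an initial segment with at most $M\min\{1,f_{i_0+i}+g_{j_0+j}\}+2$ elements. Hence $A+A'$ has at most $Mm_k^*+3$ elements there, where $m_k^*$ is the maximum of $m^*$ within distance $3/n$ of $(i_0+j_0+k)/n$. Apply Theorem \ref{thmC} and let $M\to\infty$. We obtain
\[
\int_0^1\sup_{|c'-c|\le4/n}m^*(c')\,dc\ge(1-2\eta)\min\{1,\beta+\lambda-2\eta\}.
\]
Now let $n\to\infty$, using upper semicontinuity, and then let $\eta\to0$.

(ii) Take a partition $0=\lambda_0<\dots<\lambda_k=1$ of mesh at most $\eta$ that contains $\beta$. Let $y_i$ minimize $B(y)-\lambda_iy$ on $[0,z]$, with $y_0=0$ and $y_k=z$. The $y_i$ are nondecreasing. On $[y_i,y_{i+1}]$ we have $B(y)-B(y_i)\ge\lambda_i(y-y_i)$, and the average of $g$ is at most $\lambda_{i+1}$.

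Apply (i) to $f$, $g(y_i+\cdot)$ and $m(y_i+\cdot)$. The average of $m$ on $[y_i,y_{i+1}]$ is at least $2\lambda_i$ if $\lambda_i<\beta$. It is at least $\frac32\beta+\frac12\lambda_i$ if $\lambda_i\ge\beta$, because $\beta\le1/3$. Let $y^*$ be the point corresponding to $\beta$. Summing gives
\[
\int_0^zm\ge2B(y^*)+\tfrac32\beta(z-y^*)+\tfrac12(B(z)-B(y^*))-2\eta z.
\]
Use $B(y^*)\ge\beta y^*-\kappa$ and let $\eta\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_main}
The case $s=2$ follows by letting $s\uparrow2$. So assume $1\le s<2$ and put
\[
\beta=(2-s)/3\in(0,1/3].
\]
Cut $\mathcal C$ into finitely many pieces, rotate them, and extend them if necessary. We may then assume that the curve is parametrized by $\xi(v)$, $0\le v<1$, with
\[
\xi'(v)=\zeta(v)(-v,1),\qquad|\zeta(v)|\approx1.
\]
We regard $\gamma$ as a measure on $[0,1)$, and choose $\delta=2^{-N}\approx1/R$. For a finite union of intervals $U\subset[0,1)$, put
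\[
F_U(x)=\int_Ue^{-2\pi iRx\cdot\xi(v)}\,d\gamma(v),\qquad A_U(x)=\sup_{J\text{ interval}}|F_{U\cap J}(x)|.
\]
We prove the required bound for $A_{[0,1)}$.

Suppose that it fails for some $\e>0$ along a sequence $R\to\infty$, with $\mu$ and $\gamma$ depending on $R$. By dyadic pigeonholing, along a subsequence there are sets $Y$ and numbers $\lambda_0$ with $A_{[0,1)}\approx\lambda_0$ on $Y$ and
\begin{equation}\label{contra}
\mu(Y)=\delta^{\Sigma+o(1)},\qquad\lambda_0^2=\delta^{\alpha-\beta-S+o(1)},\qquad S>\tfrac23\Sigma\ge0.
\end{equation}
We will show that $S\le\frac23\Sigma$.

\subsection{From the level set to a profile}

\begin{lemma}\label{lem_orth}\leavevmode
\begin{itemize}
\item[(i)] If $U$ is contained in an interval $I\subset[0,1)$, then
\[
A_U(x+y)\lesssim\Big(1+R|I|\sup_{v\in I}|y_2-vy_1|\Big)A_U(x).
\]
\item[(ii)] Let $U$ be a union of distinct dyadic intervals $I'$ of length $r\ge\delta$. On a vertical segment through $x$ of length $\approx\delta/r$, the average of $A_U^2$ is $\lesssim N^2\sum_{I'}A_{I'}(x)^2$.
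\end{itemize}
\end{lemma}

\begin{proof}
The derivative of $e^{-2\pi iRy\cdot\xi(v)}$ is $O(R|y_2-vy_1|)$, so (i) follows by integration by parts.

For (ii), multiply $F_{I'}(x+te_2)$ by $\varphi(tr/\delta)$. Here $\varphi$ is a Schwartz function with compactly supported Fourier transform and $|\varphi|\ge1$ on a large interval. The products have boundedly overlapping Fourier supports in $t$. By Plancherel's theorem and (i), for any subfamily of the $I'$, the average of $|\sum F_{I'}|^2$ on the segment is $\lesssim\sum A_{I'}(x)^2$.

An interval $J$ is a union of parts of at most two dyadic intervals of length $r$ and at most two dyadic intervals of each length $2^{-k}\ge r$. Hence
\[
A_U\le2\Big(\sum_{I'}A_{I'}^2\Big)^{1/2}+2\sum_{2^{-k}\ge r}\Big(\sum_{K\text{ dyadic},\,|K|=2^{-k}}|F_{U\cap K}|^2\Big)^{1/2}.
\]
There are $O(N)$ terms, and (ii) follows.
\end{proof}

For an even integer $n$ and a profile $H$, write $h(i,j,k)=nH(i/n,j/n,k/n)$ for integers $i,j,k$. Let $D_1,D_2,D_3$ denote forward differences. By \eqref{H1} and \eqref{H2}, each $D_ih$ lies in $[0,1]$ and does not increase when the other two arguments increase.

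\begin{lemma}\label{lem_profile}
For each even $n$ there are a profile $H_n$ and real numbers $\ell_a\le w_a$, $0\le a<n/2$, such that the associated function $h$ satisfies:
\begin{itemize}
\item[(a)] $h(0,j,j)\ge sj-n\Sigma$ for $0\le j\le n$;
\item[(b)] $D_1h(a,j,k)\ge w_a$ for $a<n/2$;
\item[(c)] $D_2h(a,n-a-1,n-2a)\le1-\ell_a$ for $a<n/2$;
\item[(d)] for $0\le y\le n/2$,
\[
h(\tfrac n2,\tfrac n2,0)-h(y,y,0)\le\tfrac n2-y+\sum_{a<n/2}(\ell_a+w_a)-n(\beta+S).
\]
\end{itemize}
\end{lemma}

\begin{proof}
In this proof, types of cells are written in units of $1/n$. Choose $X$ according to the normalized restriction of $\mu$ to $Y$. We construct random dyadic intervals $[0,1)=I_0\supset I_1\supset\dots\supset I_{n/2}$ with $|I_a|=\delta^{a/n}$, and dyadic numbers $\lambda_1,\dots,\lambda_{n/2}$, so that $A_{I_a}(X)\approx\lambda_a$.

Suppose that $I_a$ has been chosen. Its \emph{children} are its dyadic subintervals of length $\delta^{(a+1)/n}$. Let $P$ be the cell of type $(a,n-a-1,n-2a)$ with slope interval $I_a$ that contains $X$, and let $x_P$ be its center. By Lemma \ref{lem_orth}(i), $A_{I'}\approx A_{I'}(x_P)$ on $P$ for every child $I'$.

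For dyadic $\lambda$, let $U(\lambda)$ be the union of the children with $\lambda\le A_{I'}(x_P)<2\lambda$. The classes with $\lambda<\delta\lambda_a$ contribute $O(\delta^{1/2}\lambda_a)$ to $A_{I_a}(X)$. The nonempty classes have $\lambda\lesssim\lambda_a$. So we can choose $\lambda_{a+1}\ge\delta\lambda_a$, measurably in $X$, with
\begin{equation}\label{class}
A_{U(\lambda_{a+1})}(X)\gtrsim\lambda_a/N.
\end{equation}
Let the number of children in this class lie in $[M_a,2M_a)$, with $M_a$ dyadic. Choose $I_{a+1}$ uniformly among them. Finally, let $v$ be the left endpoint of $I_{n/2}$.

The sequence $(\lambda_{a+1},M_a)_a$ takes $N^{O(n)}$ values. Condition on the most likely value, and then apply Lemma \ref{lem_unif}. Let $\Omega$ be the resulting event and $H_n$ the profile. Along a subsequence,
\[
\lambda_a=\delta^{l_a/n+o(1)},\qquad M_a=\delta^{-w_a/n+o(1)}.
\]
Put $\ell_a=2(l_{a+1}-l_a)-w_a$. By \eqref{class}, $\lambda_a\lesssim NM_a\lambda_{a+1}$, so $\ell_a\le w_a$.

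Part (a) follows from the hypothesis on $\mu$ and $\Prob(\Omega)=\delta^{o(1)}$. For (b), an atom $C$ of $W(a/n,j/n,k/n)$ depends only on $X$ and $I_a$. Hence, for every $I'$,
\[
\Prob(C\cap\{I_{a+1}=I'\}\cap\Omega)\le\Prob(C)/M_a.
\]
Together with \eqref{cond}, this gives (b).

For (c), fix $I_a$ and $P$. On $\Omega$ these specify $U=U(\lambda_{a+1})$. By Lemma \ref{lem_orth}(ii), the average of $A_U^2$ on $P$ is $\lesssim N^2M_a\lambda_{a+1}^2$. The cell $P$ splits into $\approx\delta^{-1/n}$ cells of type $(a,n-a,n-2a)$, and the values of $A_U$ on each of these are comparable. By \eqref{class}, the number of them that can contain $X$ is
\[
\lesssim N^4\delta^{-1/n}M_a\lambda_{a+1}^2\lambda_a^{-2}=\delta^{-(1-\ell_a)/n+o(1)}.
\]
Entropy is at most the logarithm of the number of values, so (c) follows.

For (d), fix a cell $P^*$ of type $(y,y,0)$ and its slope interval $I^*$. For dyadic $I\subset I^*$ of length $\delta^{1/2}$, consider the cells of type $(n/2,n/2,0)$ with slope interval $I$ that meet $P^*$. They have area $\approx\delta^{1/2}$, and the values of $A_I$ on each are comparable. They lie in a bounded vertical enlargement of $P^*$, which has area $\approx\delta^{y/n}$.

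Apply Lemma \ref{lem_orth}(ii) with $r=\delta^{1-y/n}$ and $A_{I'}\le|\gamma|(I')$. The average of $A_I^2$ on the enlargement is $\lesssim N^2r^\alpha|\gamma|(I)$. Also $r^\alpha|\gamma|(I^*)\lesssim\delta^\alpha$. So the number of pairs consisting of an interval $I$ and such a cell on which $A_I\approx\lambda_{n/2}$ is
\[
\lesssim N^2\delta^{y/n-1/2+\alpha}\lambda_{n/2}^{-2}.
\]
This proves (d), since $2l_{n/2}=\sum_a(\ell_a+w_a)+2l_0$ and $2l_0=n(\alpha-\beta-S)$.
\end{proof}

\subsection{A potential on a triangle}
Fix $n$ and the data of Lemma \ref{lem_profile}. For integers $0\le b\le a$ with $a+b\le n$, put
\begin{gather*}
u(a,b)=(b,\,n-a,\,n-a-b),\\
\omega(a,b)=D_1h(u(a,b)),\qquad\tau(a,b)=D_2h(u(a,b)-e_2),
\end{gather*}
where $\tau$ is defined for $a<n$. Thus $\omega$ is the entropy of the next digit of the slope, and $\tau$ is that of the last transverse digit of the point. For $b<\min\{a,n-a\}$ we have
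\begin{equation}\label{exchange}
\max\{0,\ \tau(a,b)-\tau(a,b+1)\}\le\omega(a+1,b)-\omega(a,b).
\end{equation}
Indeed, with $(b,j,k)=u(a,b)-e_2$,
\[
0\le D_2h(b,j,k)-D_2h(b+1,j,k)=D_1h(b,j,k)-D_1h(b,j+1,k).
\]
The four terms are, in order, equal to $\tau(a,b)$, at most $\tau(a,b+1)$, at most $\omega(a+1,b)$, and equal to $\omega(a,b)$.

Define $\Psi(a,b)$ for $b\le a$ by the following three rules.
\begin{itemize}
\item On the diagonal, $\Psi(a,a)=\sum_{i<a}(\ell_i+w_i)$.
\item On the side $a+b=n$, the function $Q(a,b)=h(u(a,b))+a-\Psi(a,b)$ is constant.
\item For $b<\min\{a,n-a\}$, $\Psi(a,b+1)-\Psi(a,b)=\omega(a,b)$.
\end{itemize}
Extend $\Psi$ to the whole triangle $a,b\ge0$, $a+b\le n$, by $\Psi(b,a)=\Psi(a,b)$.

\begin{lemma}\label{lem_psi}\leavevmode
\begin{itemize}
\item[(i)] $\Psi(0,0)=0$, and $\Psi(a,b)\ge n(\beta+S)$ when $a+b=n$.
\item[(ii)] $\Psi(a+1,b)-\Psi(a,b)\le1-\tau(a,b)$ when $b\le a$ and $a+b<n$.
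\item[(iii)] The mixed second differences of $\Psi$ are nonnegative.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) restates (d). For (ii), write $\partial(a,b)=\Psi(a+1,b)-\Psi(a,b)$. We first treat the largest allowed value of $b$. If $a<n/2$, then (b) and (c) give
\begin{equation}\label{diag}
\partial(a,a)=\ell_a+w_a-\omega(a+1,a)\le\ell_a\le1-\tau(a,a).
\end{equation}
If $a\ge n/2$ and $b=n-a-1$, then
\[
\Psi(a+1,b)-\Psi(a,b+1)=1+h(b,b,0)-h(b+1,b+1,0)=1-\omega(a+1,b)-\tau(a,b+1).
\]
Adding $\omega(a,b)$ and using \eqref{exchange} gives (ii). For smaller $b$,
\[
\partial(a,b)=\partial(a,b+1)-\big(\omega(a+1,b)-\omega(a,b)\big),
\]
so (ii) follows from \eqref{exchange} by downward induction.

Off the diagonal, (iii) follows from \eqref{exchange} and symmetry. On the diagonal, the mixed difference is $\omega(a+1,a)-\partial(a,a)\ge w_a-\ell_a\ge0$, by (b) and \eqref{diag}.
\end{proof}

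Let $\rho$ minimize $\Psi(a,0)-\beta a$ over $0\le a\le n$. Put $z=n-\rho$ and $\kappa=\beta\rho-\Psi(\rho,0)\ge0$. For $\rho\le a<n$ and $0\le b<z$, define
\[
f_a=\big(\Psi(a+1,0)-\Psi(a,0)\big)_+,\qquad g_b=\big(\Psi(\rho,b+1)-\Psi(\rho,b)\big)_+.
\]
These numbers lie in $[0,1]$. By Lemma \ref{lem_psi}(iii), $\Psi(\rho,y)-\Psi(\rho,0)\ge\Psi(0,y)\ge\beta y-\kappa$. Together with the choice of $\rho$ and Lemma \ref{lem_psi}(i), this gives, for $0\le y\le z$,
\begin{equation}\label{sums}
\sum_{i<y}f_{\rho+i}\ge\beta y,\qquad\sum_{b<y}g_b\ge\beta y-\kappa,\qquad\sum_{b<z}g_b\ge\beta z+\kappa+nS.
\end{equation}
Now let $b<a$, $a\ge\rho$ and $a+b<n$. Parts (ii) and (iii) of the lemma and the symmetry of $\Psi$ give
\begin{equation}\label{rates}
\begin{aligned}
&1-\tau(a,b)\ge f_a,\qquad\omega(a,b)\ge g_b,\\
&1-\tau(a,b)\ge g_a,\qquad\omega(a,b)\ge f_b\qquad\text{if also }b\ge\rho.
\end{aligned}
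\end{equation}

It remains to use (a). We move from the side $a+b=n$ to $(\rho,0)$. If $\rho\ge n/2$, we start at $(\rho,z)$ and decrease $b$. Otherwise we follow the diagonal from $(n/2,n/2)$ to $(\rho,\rho)$ and then decrease $b$. The definitions give
\[
Q(a,b)=Q(a,b+1)+D_3h(u(a,b+1)),
\]
while (b) and (c) give
\[
Q(a,a)\le Q(a+1,a+1)+\sum_{k=n-2a-2}^{n-2a-1}D_3h(a+1,n-a-1,k).
\]
Along the path, each $k\in\{0,\dots,z-1\}$ contributes exactly one term $D_3h(i_k,j_k,k)$, where
\begin{equation}\label{path}
i_k\ge\min\{z-k,\tfrac{n-k}2\}-1,\qquad j_k\ge\min\{z,\tfrac{n+k}2\}-1.
\end{equation}
Write this term as $1-m_k$. Since $Q=n-\Psi(n,0)$ on the side $a+b=n$,
\[
h(0,z,z)\le2z-\big(\Psi(n,0)-\Psi(\rho,0)\big)-\sum_{k<z}m_k.
\]
By (a), Lemma \ref{lem_psi}(i) and $2-s=3\beta$, we conclude that
\begin{equation}\label{upper}
\sum_{k<z}m_k\le2\beta z-\kappa+n(\Sigma-S).
\end{equation}

\subsection{Passage to the limit}
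Let $n\to\infty$. Along a subsequence, $H_n$ converges uniformly to a function $H$, which is a profile by Lemma \ref{lem_unif}. We may assume that $\rho/n$, $z/n$ and $\kappa/n$ converge, and we now use $\rho$, $z=1-\rho$ and $\kappa$ for the limits. Regard $(f_a)$, $(g_b)$ and $(m_k)$ as step functions on $[0,1]$ with steps of length $1/n$, extended by zero. We may assume that they converge weakly in $L^2$ to $f,g,m:[0,1]\to[0,1]$. By \eqref{sums} and \eqref{upper}, for $0\le y\le z$,
\begin{gather}
\int_\rho^{\rho+y}f\ge\beta y,\qquad\int_0^yg\ge\beta y-\kappa,\qquad\int_0^zg\ge\beta z+\kappa+S,\label{limsums}\\
\int_0^zm\le2\beta z-\kappa+\Sigma-S.\label{limupper}
\end{gather}
In particular $z>0$.

\begin{lemma}\label{lem_point}
For almost every $(a,b)$ with $a>\rho$, $b>0$, $a+b<1$ and $f(a)g(b)>0$,
\[
m(1-a-b)\ge\min\{1,f(a)+g(b)\}.
\]
\end{lemma}

\begin{proof}
Consider a point with $a>\max\{\rho,b\}$, $b>0$ and $a+b<1$. Put $p=1-a$ and $q=1-a-b$. Let $(\phi,\psi)$ be $(f,g)$; if $b>\rho$, we also allow $(\phi,\psi)=(g,f)$. For all sufficiently small $t$ and $0\le t'\le t$, we claim that
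\begin{align}
H(b+t,p+t,q)-H(b+t,p,q)&\le t-\int_{a-t}^a\phi,\label{W1}\\
H(b+t',p+t,q+t)-H(b,p+t,q+t)&\ge\int_b^{b+t'}\psi,\label{W2}\\
H(b+t,p+t,q+t)-H(b+t,p+t,q)&\ge t-\int_q^{q+t}m.\label{W3}
\end{align}
To see this, let $B,K,T$ be the integer parts of $nb,nq,nt$, and put $P=B+K$. For $P\le j<P+T$,
\[
D_2h(B+T,j,K)\le D_2h(j+1-K,j,K)=\tau(n-j-1,\,j+1-K).
\]
For $B\le i<B+T$,
\[
D_1h(i,P+T,K+T)\ge D_1h(i,P+2T,P+2T-i)=\omega(n-P-2T,\,i).
\]
If $t$ is small and $n$ is large, \eqref{rates} applies at all these points. Also $p<z$ and $2b+q<1$, so \eqref{path} gives $i_k\ge B+T$ and $j_k\ge P+T$ for $K\le k<K+T$. Hence
\[
D_3h(B+T,P+T,k)\ge1-m_k.
\]
Summing these three inequalities, dividing by $n$ and letting $n\to\infty$ proves the claim.

Next put $V_t(b,q)=H(b+t,b+q,q)-H(b,b+q,q)$. This lies in $[0,t]$ and is nonincreasing in $q$. Thus $J_t(b,q)=V_t(b,q)-V_t(b,q+t)$ is nonnegative, and its integral in $q$ is at most $t^2$. It follows that $\sum_k2^kJ_{2^{-k}}$ is integrable, so
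\begin{equation}\label{small}
J_t(b,q)=o(t)\quad\text{as }t=2^{-k}\to0,\quad\text{for almost every }(b,q).
\end{equation}

Assume that \eqref{small} holds at our point and that $a,b,q$ are Lebesgue points of $\phi,\psi,m$, respectively. This excludes only a null set. Suppose that $\phi(a)\psi(b)>0$ and $m(q)<1$. By \eqref{W2} and \eqref{W3}, Lemma \ref{lem_inc} applies with any positive constants smaller than $\psi(b)$ and $1-m(q)$, provided $t_0$ is small. Therefore
\[
\liminf_{t\to0}\mathcal I(t)/t\ge\min\{1,\ \psi(b)+1-m(q)\}.
\]
On the other hand,
\[
\mathcal I(t)=J_t(b,q)+H(b+t,p+t,q)-H(b+t,p,q).
\]
By \eqref{W1} and \eqref{small}, the lower limit is at most $1-\phi(a)<1$. So $m(q)\ge\phi(a)+\psi(b)$. Including the case $m(q)=1$, we have shown that $m(q)\ge\min\{1,\phi(a)+\psi(b)\}$.

The choice $(\phi,\psi)=(f,g)$ proves the lemma for $b<a$. For $b>a>\rho$, use the point $(b,a)$ and the choice $(g,f)$.
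\end{proof}

By Lemma \ref{lem_point} and \eqref{limsums}, the functions $f(\rho+\cdot)$, $g$ and $m(z-\cdot)$ satisfy the hypotheses of Lemma \ref{lem_mann}(ii). Hence
\[
\int_0^zm\ge\tfrac32(\beta z-\kappa)+\tfrac12(\beta z+\kappa+S)=2\beta z-\kappa+\tfrac12S.
\]
Comparison with \eqref{limupper} gives $S\le\frac23\Sigma$. This contradicts \eqref{contra} and proves Theorem \ref{thm_main}.\qed

\section{Proofs of Corollary \ref{cor} and Theorem \ref{thm_pack}}\label{sec_cons}

\subsection{Proof of Corollary \ref{cor}}
Choose a function $u$ of modulus one with $u(\xi)\widehat\mu(R\xi)=|\widehat\mu(R\xi)|$. By Fubini's theorem and H\"older's inequality,
\[
\int|\widehat\mu(R\xi)|\,d\gamma(\xi)=\int\widehat{u\gamma}(Rx)\,d\mu(x)\lesssim\|\widehat{u\gamma}(R\,\cdot)\|_{L^3(\mu)}.
\]
If $s\ge1$, Theorem \ref{thm_main} gives (i). If $s<1$, a constant multiple of $R^{s-1}\mu$ satisfies the hypothesis of that theorem with exponent one. The norm is then $\lesssim R^{(1-s)/3+1/6-\alpha/2+\e}$, which again gives (i).

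Taking $\gamma$ to be arc length gives $\sigma_1(s)\ge c(s)/2$. The bound $\sigma_1(1)\le1/3$ is Example \ref{ex_circle} below.\qed

\subsection{Proof of Theorem \ref{thm_pack}}
Part (i) is trivial if $s=0$ or $\dH G=0$. Otherwise take $0<s'<s$ and $0<\alpha<\dH G$. Choose compactly supported probability measures $\mu$ on $E$ and $\gamma$ on $G$ that are $s'$-Frostman and $\alpha$-Frostman. The image $\nu$ of $\gamma\times\mu$ under $(g,x)\mapsto gx$ is supported in $GE$, and
\[
\widehat\nu(\xi)=\int\widehat\mu(g^{-1}\xi)\,d\gamma(g).
\]
The image of $\gamma$ under $g\mapsto g^{-1}\xi/|\xi|$ is $\alpha$-Frostman on $S^1$, uniformly in $\xi$. After a dilation of $\mu$, Corollary \ref{cor} gives
\[
|\widehat\nu(\xi)|^2\lesssim|\xi|^{-(c(s')+\alpha-1)+\e},\qquad|\xi|\ge1.\]
Letting $s'\uparrow s$, $\alpha\uparrow\dH G$ and $\e\to0$ proves (i).

The rest is the convolution argument of Hambrook and Taylor \cite{HT}. Let $0<a<\dF(GE)$ and $0<t<\dH Z$. Take $\nu$ on $GE$ with $|\widehat\nu(\xi)|^2\lesssim|\xi|^{-a}$, and take $\nu'$ on $Z$ with finite $t$-energy. Then $\nu*\nu'$ is supported in $GE+Z$, and
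\[
\int|\widehat{\nu*\nu'}(\xi)|^2(1+|\xi|)^{a+t-2}\,d\xi<\infty.
\]
So $\nu*\nu'$ has an $L^2$ density if $a+t\ge2$, and finite $(a+t)$-energy otherwise. This proves (ii) and (iii) when both dimensions are positive. If one of them is zero, the hypothesis of (ii) fails, and (iii) holds because $GE+Z$ contains translates of both $GE$ and $Z$.\qed

\section{Examples}\label{sec_ex}
The first two examples are of standard type and concern Theorem \ref{thm_main}.

\begin{example}\label{ex_circle}
Let $K=\lfloor R^{1/3}\rfloor$, and let $\xi_1,\dots,\xi_K$ be equally spaced on $S^1$. Fix a small $\eta>0$. Let $P_k$ be the rectangle centered at $x_k=(k/(2K),0)$, of length $\eta R^{-1/3}$ along $\xi_k$ and width $\eta R^{-2/3}$. For signs $\e_k$, put
\[
d\mu=\sum_k\frac{1+\e_k\cos(2\pi R\xi_k\cdot(x-x_k))}{K\,\mathcal L^2(P_k)}\,\mathbf 1_{P_k}(x)\,dx.
\]
This measure is $1$-Frostman, uniformly in $R$. If $\xi\in S^1$ and $|\xi-\xi_k|\le R^{-1/3}$, then $R(\xi-\xi_k)\cdot(x-x_k)=O(\eta)$ on $P_k$. The coefficient of $\e_k$ in $\widehat\mu(R\xi)$ therefore has modulus $\gtrsim1/K$. These arcs cover a fixed proportion of the circle. Averaging over the signs, we find a choice with $\|\widehat\mu(R\,\cdot)\|_{L^1(S^1)}\gtrsim R^{-1/3}$. Hence $\sigma_1(1)\le1/3$.
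\end{example}

\begin{example}
Let $1\le s<2$, $\alpha=(2-s)/3$ and $M=\lfloor R^\alpha\rfloor$. Let $\gamma$ be the uniform probability measure on the points $(k/M,k^2/M^2)$, $1\le k\le M$. Then $\widehat\gamma(Rx)=1$ on the lattice $(M/R)\Z\times(M^2/R)\Z$. Let $\mu$ be the uniform probability measure on the lattice points in $B(0,1)$. For $r\ge1/R$ we have $\gamma(B(x,r))\lesssim r^\alpha$ and
\[
\mu(B(x,r))\lesssim\max\{r,M/R\}\max\{r,M^2/R\}\lesssim r^s.
\]
So the power of $R$ in Theorem \ref{thm_main} cannot be lowered for the parabola at this value of $\alpha$.
\end{example}

The last two examples prove Theorem \ref{thm_ex}. They use train tracks, as in \cite{GIOW}, with a separate set of tracks for each short arc of rotations. We identify $\R^2$ with $\mathbb C$ and use the motions $\theta(x)=e^{i\phi}x+z$ with $(\phi,z)\in[0,1]^3$.

We need the following iteration. Suppose that $\Lambda_\delta$ are closed subsets of the unit cube with null boundaries. Suppose that their normalized Lebesgue measures, with densities $\varrho_\delta$, converge weakly to Lebesgue measure as $\delta\to0$ and are uniformly $t'$-Frostman. Let $\nu$ have a bounded Riemann integrable density, and let $t<t'$ and $\eta>0$. For small $\delta$, the total masses of $\varrho_\delta\nu$ and $\nu$ differ by at most $\eta$, and
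\[
(\varrho_\delta\nu)(B(x,r))\le\nu(B(x,r))+\eta r^t\qquad\text{for all }x,r.
\]
For small $r$ this follows from the Frostman bound, and for the other $r$ from weak convergence. Repeat this step with $t_k\uparrow t_\infty$ and $\sum\eta_k<1/2$, allowing the family $\Lambda_\delta$ to change at each step. A weak limit of the resulting measures shows that $\dH\bigcap_k\Lambda_{\delta_k}\ge t_\infty$, provided $\delta_k\to0$ fast enough.

\begin{example}[Theorem \ref{thm_ex}(i)]
Fix $0<\kappa<1/4$ and a height $y\in[0,1]$. Put
\[
E_\delta=\{x\in[0,1]^2:\dist(x_1,\delta^{3/4}\Z)\le\delta,\ |x_2-y|\le\delta^{1/2}\}.
\]
Let $\Theta_\delta$ consist of the motions such that, for some $\psi\in\delta^\kappa\Z$,
\[
|\phi-\psi|\le\delta^{1/2},\qquad\dist\big(\operatorname{Re}(e^{-i\psi}\theta(iy)),\delta^{3/4}\Z\big)\le\delta.
\]
For $x\in E_\delta$ and such $\theta$, the number
\[
\operatorname{Re}(e^{-i\psi}\theta(x))=\operatorname{Re}(e^{-i\psi}\theta(iy))+x_1\cos(\phi-\psi)-(x_2-y)\sin(\phi-\psi)
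\]
is within $O(\delta)$ of $\delta^{3/4}\Z$. Hence $\mathcal L^2(\Theta_\delta(E_\delta))\lesssim\delta^{1/4-\kappa}$.

For $r\le1$ and $0<d'<d$, write $\langle d,d'\rangle=\min\{d/d',\max\{1,d/r\}\}$. This bounds, up to a constant, the average density on an interval of length $r$ of a normalized measure on intervals of length $d'$ spaced $d$ apart. The normalized measure on $\Theta_\delta$ gives a ball of radius $r$ mass
\[
\lesssim r^3\langle\delta^\kappa,\delta^{1/2}\rangle\langle\delta^{3/4},\delta\rangle\lesssim r^{2+2\kappa}.
\]
It suffices to check the last inequality at $r=\delta^{1/2}$ and $r=\delta$. These measures converge weakly to Lebesgue measure.

To construct $E$, keep a queue of squares with masses, starting with $[0,1]^2$ of mass one. At step $k$, remove the first square $Q$, of side $\varrho$, and let $y$ be the height of its center. Add to the end of the queue $\approx\varrho\delta_k^{-5/4}$ closed squares of side $\delta_k$, separated by $\delta_k$ and evenly spread in $Q\cap E_{\delta_k}$. They share the mass of $Q$ equally. Use this height $y$, with $\kappa=\kappa_k\uparrow1/4$, to define $\Theta_{\delta_k}$. Choose $\delta_k$ so small that the iteration above applies and $\mathcal L^2(\Theta_{\delta_k}(E_{\delta_k}))\le2^{-k}$.

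Let $E$ be the limit set and $\Theta=\bigcap_k\Theta_{\delta_k}$, so that $\dH\Theta\ge5/2$. Every point of $E$ lies in $E_{\delta_k}$ for infinitely many $k$. By the Borel--Cantelli lemma, $\mathcal L^2(\Theta(E))=0$.

A ball of radius $r\gtrsim\delta_k$ meets a fraction $\lesssim\min\{1,r/\varrho\}$ of the squares placed in $Q$. So a square of generation $j$ and side $\varrho$ has mass at most $C^j\varrho$. Given a ball of radius $r$, take the smallest square containing its intersection with $E$, say of generation $j$ and side $\varrho$. The ball has mass at most $C^{j+1}\min\{\varrho,r\}\le C^{j+1}\varrho^{1-s}r^s$. Since the sides decrease as fast as we wish, this is $\lesssim r^s$ for every $s<1$. Thus $\dH E\ge1$.
\end{example}

\begin{example}[Theorem \ref{thm_ex}(ii)]
Put $\beta=(2-s)/3$, $b=(1-3\beta)/2$ and $\Delta=\delta^{1-\beta/2}$, and fix $0<\kappa<\beta/2$. Let
\[
E_\delta=\{x\in[0,1]^2:\dist(x_1,\Delta\Z)\le\delta,\ \dist(x_2,\delta^b\Z)\le\delta^{1/2}\}.
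\]
Let $\Theta_\delta$ consist of the motions such that, for some $\psi\in\delta^\kappa\Z$,
\[
|\phi-\psi|\le\delta^{1/2},\qquad\dist(\phi-\psi,\delta^{1/2+\beta}\Z)\le\delta,\qquad\dist(\operatorname{Re}(e^{-i\psi}z),\Delta\Z)\le\delta.
\]
Since $\delta^{1/2+\beta}\delta^b=\Delta$, for $x\in E_\delta$ the number
\[
\operatorname{Re}(e^{-i\psi}\theta(x))=\operatorname{Re}(e^{-i\psi}z)+x_1-(\phi-\psi)x_2+O(\delta)
\]
is within $O(\delta)$ of $\Delta\Z$. Hence $\mathcal L^2(\Theta_\delta(E_\delta))\lesssim\delta^{\beta/2-\kappa}$.

The normalized measures on $E_\delta$ and $\Theta_\delta$ converge weakly to Lebesgue measure. Up to constants, they give a ball of radius $r$ mass at most
\[
r^2\langle\delta^b,\delta^{1/2}\rangle\langle\Delta,\delta\rangle\lesssim r^s
\qquad\text{and}\qquad
r^3\langle\delta^\kappa,\delta^{1/2}\rangle\langle\delta^{1/2+\beta},\delta\rangle\langle\Delta,\delta\rangle\lesssim r^{2+2\kappa},
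\]
respectively. Again it suffices to check $r=\delta^{1/2}$ and $r=\delta$. Apply the iteration to both families at once, with $\kappa_k\uparrow\beta/2$ and $\delta_k^{\beta/2-\kappa_k}\to0$. The sets $E=\bigcap_kE_{\delta_k}$ and $\Theta=\bigcap_k\Theta_{\delta_k}$ satisfy $\dH E\ge s$, $\dH\Theta\ge2+\beta$ and $\mathcal L^2(\Theta(E))=0$.
\end{example}

\end{document}
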